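\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}
\usepackage[hidelinks]{hyperref}
\newcommand{\eps}{\varepsilon}
\newcommand{\nn}{\overline{e}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}

\title{Clique Factors and Equitable Colorings\\ below the Hajnal--Szemer\'edi Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Hajnal--Szemer\'edi theorem says that every graph of maximum degree less than $k$ has an equitable $k$-coloring. We show that, up to a linear distance beyond this bound, all minimal obstructions are small. There is an absolute constant $\eps>0$ such that, for large $k$, a graph of maximum degree at most $(1+\eps)k$ is equitably $k$-colorable whenever all its subgraphs on at most $2k$ vertices are. The order of the graph is arbitrary. We deduce a sharp equitable version of a theorem of Reed: for $0\le t\le\eps k$, the conditions $\Delta\le k+t$ and $\omega\le k-t$ force an equitable $k$-coloring, apart from an explicit parity obstruction. In the complement this gives a counterpart of the Ramsey--Tur\'an theorem of Knierim and Su that has no error term and allows $r$ to grow with $n$. If $r\ge3$, $n/r$ is a large integer and $(1-\eps)n/r\le\alpha(G)<n/r$, then $\delta(G)\ge(1-\frac2r)n+\alpha(G)-1$ forces a $K_r$-factor.
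\end{abstract}

\section{Introduction}

A $K_r$-tiling of a graph is a family of pairwise disjoint copies of $K_r$, and a $K_r$-factor is a $K_r$-tiling that uses every vertex. The minimum degree that forces a $K_r$-factor has been known since 1970.

\begin{theorem}[Hajnal and Szemer\'edi \cite{HS}]\label{thm:HS}
If $r$ divides $n$, then every $n$-vertex graph $G$ with $\delta(G)\ge(1-\frac1r)n$ has a $K_r$-factor.
\end{theorem}

The standard obstruction below this bound is an independent set of size $n/r+1$. Balogh, Molla and Sharifzadeh \cite{BMS} and Nenadov and Pehova \cite{NP} showed that the bound drops when the independence number is $o(n)$, and Knierim and Su found out how far it drops.

\begin{theorem}[Knierim and Su \cite{KS}]\label{thm:KS}
For $r\ge4$ and $\mu>0$ there is $\gamma>0$ such that, for large $n$ divisible by $r$, every $n$-vertex graph $G$ with $\delta(G)\ge(1-\frac2r+\mu)n$ and $\alpha(G)<\gamma n$ has a $K_r$-factor.
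\end{theorem}

Later work \cite{CHKWY,CHY,HHWY} replaced independent sets by $K_\ell$-free sets, again of size $o(n)$. At the end of their paper, Knierim and Su ask what can be said when the independence number is linear and is pushed towards $n/r$. The present paper studies the range near $n/r$, for all $r$ at once.

It is convenient to pass to the complement. A proper $k$-coloring is \emph{equitable} if the sizes of its $k$ classes differ by at most one. For $n=rk$, a $K_r$-factor is an equitable $k$-coloring of the complement. In this language Theorem~\ref{thm:HS} assumes $\Delta<k$, while Theorem~\ref{thm:KS} allows $\Delta$ to be almost $2k$ if $\omega=o(k)$ and $n/k$ is fixed. Both lie on the line $\Delta+\omega\approx2k$ suggested by Reed's conjecture $\chi\le\lceil(\Delta+1+\omega)/2\rceil$. Reed \cite{Reed98} proved his conjecture when $\Delta$ is large and $\omega\ge(1-\eps)\Delta$.

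For equitable colorings, already the first step $\Delta=k$ is the subject of a conjecture of Chen, Lih and Wu \cite{CLW}. It states that for $k\ge3$ the only connected graphs with $\Delta\le k$ and no equitable $k$-coloring are $K_{k+1}$ and, for odd $k$, $K_{k,k}$. Kierstead and Kostochka \cite{KK10} formulated a version for disconnected graphs. The conjecture has been verified for $k\le4$ \cite{CLW,KK12} and for $n\le4k$ \cite{KK15}. The results closest to ours concern large graphs with $n/k$ bounded. In that setting Cheng, Li, Sun and Wang \cite{CLSW} proved the conjecture, and Gan, Han and Hu \cite{GHH} studied the decision problem when $\Delta-k$ is a constant.

We allow $\Delta-k$ to be linear in $k$ and put no restriction on $n$. Call a graph \emph{$k$-exceptional} if its vertex set can be partitioned into one set of $2k$ vertices containing $K_{a,2k-a}$ for some odd $a$, and any number, possibly zero, of cliques of size $k$. Such a graph has no equitable $k$-coloring. Indeed, every color would appear exactly twice on the $K_{a,2k-a}$, both times on the same side.

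\begin{theorem}\label{thm:main}
There are $\eps>0$ and $k_0$ such that the following holds for all $k\ge k_0$. Let $G$ be a graph with $\Delta(G)\le(1+\eps)k$ in which, for every $1\le s\le k/100$, every set of $k+s$ vertices contains $s$ pairwise disjoint non-edges. Then $G$ has an equitable $k$-coloring if and only if it is not $k$-exceptional.
\end{theorem}

A graph on $k+s\le2k$ vertices is equitably $k$-colorable precisely when it has $s$ disjoint non-edges. Thus Theorem~\ref{thm:main} gives a local-to-global principle. In the next three statements, $\eps$ and $k_0$ are those of Theorem~\ref{thm:main}.

\begin{corollary}\label{cor:local}
Let $k\ge k_0$ and $\Delta(G)\le(1+\eps)k$. If every subgraph of $G$ on at most $2k$ vertices has an equitable $k$-coloring, then so does $G$.
\end{corollary}

For ordinary colorings, Molloy and Reed \cite{MR} proved a principle of this kind when $\Delta-k$ is at most about $\sqrt\Delta$, and showed that it fails beyond that point. For equitable colorings it survives up to a linear distance. Theorem~\ref{thm:main} also yields an equitable version of Reed's theorem.

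\begin{theorem}\label{thm:reed}
Let $k\ge k_0$ and $0\le t\le\eps k$ be integers. Every graph $G$ with $\Delta(G)\le k+t$ and $\omega(G)\le k-t$ has an equitable $k$-coloring, unless it is $k$-exceptional.
\end{theorem}

The special case $t=0$ gives the conjectures of \cite{CLW} and \cite{KK10} for large $k$. For $t\ge1$ there is no clique of size $k$, so all exceptions have exactly $2k$ vertices. Taking complements, with $s=k-t$, we obtain the following.

\begin{corollary}\label{cor:factor}
Let $r\ge3$, let $n/r\ge k_0$ be an integer, and let $s$ be an integer with $(1-\eps)n/r\le s<n/r$. Every $n$-vertex graph $G$ with
\[\alpha(G)\le s\qquad\text{and}\qquad\delta(G)\ge\Big(1-\frac2r\Big)n+s-1\]
has a $K_r$-factor.
\end{corollary}

The number $2k$ in Corollary~\ref{cor:local} cannot be lowered, as $K_{k,k}$ with $k$ odd shows. The degree bound in Theorem~\ref{thm:reed} is best possible for every $t$. The join of $K_{k-t-1}$ with $2t+3$ independent vertices has $\Delta=k+t+1$ and $\omega=k-t$. It has $k+t+2$ vertices but only $t+1$ disjoint non-edges.

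In Corollary~\ref{cor:factor}, with $k=n/r$ and $t=k-s\ge2$, the degree bound is tight up to $O(\sqrt{t\log t})$ for every $r$. By Kim's theorem \cite{Kim} there is a triangle-free graph on $2t+2j+1$ vertices with independence number at most $j$, for some $j=O(\sqrt{t\log t})$. Add $k-t-j$ isolated vertices, and then add vertices adjacent to everything until there are $n$ in total. The result has $\alpha\le s$ and $\delta\ge(1-\frac2r)n+s-1-j$, and it cannot be covered by $k$ cliques.

The proof of Theorem~\ref{thm:main} has three parts, which follow the preliminaries in Section~\ref{sec:prelim}. In Section~\ref{sec:near} we set aside the near-cliques of $G$ and replace the rest by a contracted graph $H$. A coloring of $H$ extends to $G$ as long as no color class dominates much of a near-clique. If $H$ has $O(k)$ vertices, we color it by absorption in Section~\ref{sec:abs}. Otherwise we use a random greedy coloring with a few spare colors, discard the colors that behave badly, and balance the others exactly. This is done in Section~\ref{sec:large}. Section~\ref{sec:finish} combines the parts. The separation into dense and sparse parts and the use of repeated colors in neighborhoods go back to Reed \cite{Reed98}.

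\section{Preliminaries}\label{sec:prelim}

We write $|G|$ for the order of $G$, $\deg(v,S)$ for the number of neighbors of $v$ in $S$, and $\nn(S)$ for the number of non-edges inside $S$. The number of colors $k$ is always large compared with all constants.

\begin{definition}
A graph is \emph{$\zeta$-sparse} if $\nn(X)\ge\zeta k^2$ for every set $X$ of $k$ vertices.
\end{definition}

Extending a set to one of size $k$ gives the next fact.

\begin{fact}\label{fact:sparse}
In a $\zeta$-sparse graph with at least $k$ vertices, every set of at least $(1-\zeta/2)k$ vertices contains at least $\zeta k^2/2$ non-edges.
\end{fact}

We use three known results.

\begin{theorem}[Haxell \cite{Hax}]\label{thm:haxell}
Let $W_1,\dots,W_m$ be disjoint vertex sets, each of size at least $2d$, in a graph of maximum degree at most $d$, where $d\ge1$. Then some independent set meets every $W_i$.
\end{theorem}

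For a set $S$ of $r$ vertices in a graph $F$, an \emph{$(S,t)$-absorber} is a set $A$ of $rt$ vertices outside $S$ such that $F[A]$ and $F[A\cup S]$ have $K_r$-factors. A set $A$ is \emph{$\xi$-absorbing} if $F[A\cup R]$ has a $K_r$-factor whenever $R$ is disjoint from $A$, $|R|\le\xi|F|$ and $r$ divides $|A|+|R|$.

\begin{lemma}[Nenadov and Pehova \cite{NP}]\label{lem:NP}
For all $r,t$ and $\phi>0$ there is $\xi>0$ such that the following holds for every large graph $F$. If every $r$-set $S$ has at least $\phi|F|$ disjoint $(S,t)$-absorbers, then $F$ has a $\xi$-absorbing set of size at most $\phi|F|$.
\end{lemma}

A \emph{fractional $K_r$-factor} gives nonnegative weights to the copies of $K_r$ so that the weights at each vertex sum to $1$.

\begin{theorem}[Kahn \cite{Kahn}]\label{thm:kahn}
For all $r$ and $\xi>0$ there is $\tau>0$ with the following property. If $F$ has a fractional $K_r$-factor in which the copies through any two vertices have total weight at most $\tau$, then $F$ has a $K_r$-tiling missing at most $\xi|F|$ vertices.
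\end{theorem}

We need two forms of the Local Lemma.

\begin{lemma}\label{lem:LLL}
Consider finitely many bad events, each determined by some of a family of independent random variables.
\begin{enumerate}[(i)]
\item Let $C$ be fixed and $k$ large. Suppose that there are at most $k^CN$ bad events, each of probability at most $\exp(-k^{1/3})$ and each sharing variables with at most $k^C$ others. Then with probability at least $e^{-N/k}$ none occurs.
\item Let $|E|$ be the number of variables of the event $E$. Suppose that, for each variable, the sum of $2^{|E|}\PP(E)$ over the bad events involving it is at most $1/2$. Then with positive probability none occurs.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply the general Local Lemma \cite[Lemma 5.1.1]{AS} with $x_E=2\exp(-k^{1/3})$ in (i) and with $x_E=2^{|E|}\PP(E)$ in (ii).
\end{proof}

The last lemma of this section will decide which colors are missing from which near-clique.

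\begin{lemma}\label{lem:balance}
Let $D_1,\dots,D_p\le k/100$ be nonnegative integers with sum $D$. Let $x_1,\dots,x_k$ be nonnegative integers such that
\begin{enumerate}[(a)]
\item they differ by at most one, or
\item they are all at most $D/k$, or
\item they are $3,1,2,\dots,2$, and $D\ge1$.
\end{enumerate}
Then there are sets $C_i\subseteq[k]$ with $|C_i|=D_i$ such that the numbers $x_c-|\{i:c\in C_i\}|$ differ by at most one.
\end{lemma}

\begin{proof}
Subtract one from a largest entry, $D$ times, breaking ties in favor of the entries decreased least often. In each case the resulting numbers differ by at most one. Let $d_c$ be the amount subtracted from $x_c$. If $D<k$, then $d_c\le1$. If $D\ge k$, then $d_c\le D/k+(\max x-\min x)+1\le4D/k$. Hence for every set $J$ of $j$ colors,
\[\sum_{c\in J}d_c\le\min\big\{D,\max\{j,4jD/k\}\big\}\le\sum_i\min\{j,D_i\},\]
where we used $\min\{j,D_i\}\ge D_i\min\{1,100j/k\}$. By the Gale--Ryser theorem there are sets $C_i$ of size $D_i$ such that each $c$ lies in exactly $d_c$ of them.
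\end{proof}

\section{Near-cliques}\label{sec:near}

In this section $\beta$ is a small absolute constant, $\eps\le\beta^{12}$, and $G$ is a graph on more than $k$ vertices that satisfies the hypotheses of Theorem~\ref{thm:main}.

A \emph{near-clique} is a set $Q$ of $k$ vertices with $\nn(Q)\le\beta^{12}k^2$. We choose $Q_1,Q_2,\dots$ for as long as possible. Each $Q_i$ is a near-clique with the fewest non-edges among those that meet every earlier $Q_j$ in fewer than $k/2$ vertices. Consequently,
\begin{equation}\label{eq:max}
\text{every near-clique $Q$ has }|Q\cap Q_j|\ge k/2\text{ for some $j$ with }\nn(Q_j)\le\nn(Q).
\end{equation}
Define the \emph{piece} $S_i$ and its error $\rho_i$ by
\[S_i=\{v:\deg(v,Q_i)\ge(1-\beta^3)k\},\qquad\rho_i=5\beta^{-3}\big(\eps+\nn(Q_i)/k^2\big)\le10\beta^9.\]
The pieces are disjoint, because a vertex in $S_i\cap S_j$ would force $|Q_i\cap Q_j|>k/2$.

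\begin{lemma}\label{lem:pieces}
\begin{enumerate}[(i)]
\item $|S_i\triangle Q_i|\le\rho_ik$, and at most $\rho_ik^2$ edges leave $S_i$.
\item A vertex in $S_i$ has at most $2\beta^3k$ neighbors outside $S_i$ and at most $2\beta^3k$ non-neighbors in $S_i$.
\item A vertex outside $S_i$ has at least $\beta^3k/2$ non-neighbors in $S_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
At most $(1+\eps)k^2-k(k-1)+2\nn(Q_i)\le\frac25\beta^3\rho_ik^2$ edges leave $Q_i$, so $|S_i\setminus Q_i|\le\beta^3\rho_ik$. Also $|Q_i\setminus S_i|\le2\nn(Q_i)/(\beta^3k-1)\le\frac35\rho_ik$. An edge leaving $S_i$ either leaves $Q_i$ or has an end in $S_i\triangle Q_i$. This proves (i). The other two parts follow from (i) and the definition of $S_i$.
\end{proof}

Let $M_i$ be a largest family of at most $\beta^8k$ disjoint non-edges in $S_i$. Each of these pairs will receive a single color, and then
\[D_i=k-|S_i|+|M_i|\]
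colors will be missing from $S_i$. The hypothesis of Theorem~\ref{thm:main} gives $D_i\ge0$, and this is the only place where it is used. Clearly $D_i\le k/100$.

\begin{lemma}\label{lem:flex}
$\nn(Q_i)\le(|M_i|+D_i)k$.
\end{lemma}

\begin{proof}
This is clear if $|M_i|=\lfloor\beta^8k\rfloor$. Otherwise the vertices of $M_i$ cover all non-edges of $S_i$, so $\nn(S_i)\le4\beta^3k|M_i|$. Let $Q$ be a $k$-set that is contained in $S_i$ or contains $S_i$. It has at most $D_i$ vertices outside $S_i$, so $\nn(Q)\le(|M_i|+D_i)k$. By Lemma~\ref{lem:pieces}(i) it meets every other $Q_j$ in fewer than $k/2$ vertices. The choice of $Q_i$ now gives $\nn(Q_i)\le\nn(Q)$.
\end{proof}

Call $x\notin S_i$ \emph{heavy for $S_i$} if $\deg(x,S_i)>\beta k$. Such a vertex lies in no piece, and it is heavy for at most $2/\beta$ pieces. At most $10\beta^8k$ vertices are heavy for a given piece. Whenever $x$ is heavy for $S_i$, we give it a \emph{partner} in $S_i$. We choose the partners so that they are distinct and not covered by $M_i$, and so that $x$ and its partners form an independent set.

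This can be done greedily. Fewer than $\beta^7k$ vertices of $S_i$ are ever partners or covered by $M_i$. If $x$ is heavy for $S_i$ only, Lemma~\ref{lem:pieces}(iii) provides a choice. If $x$ is also heavy for another piece, then it has at least $\beta k/2$ non-neighbors in $S_i$, and at most $4\beta^2k$ of these are adjacent to its other partners.

\begin{definition}[contracted graph]
For $0<\eta\le\beta^{12}$ let $I_\eta=\{i:\nn(Q_i)\le\eta k^2\}$. We \emph{keep} the pieces $S_i$ with $i\in I_\eta$. The vertices of $H_\eta$ are the following \emph{blocks}:
\begin{itemize}
\item the pairs in $M_i$, for $i\in I_\eta$;
\item for each vertex $x$ outside the kept pieces, the set formed by $x$ and its partners in kept pieces.
\end{itemize}
Two blocks are adjacent if $G$ has an edge between them or if they meet the same kept piece. A vertex of a kept piece that lies in no block is \emph{loose}. For $i\in I_\eta$, the \emph{weight} $w_i(B)$ of a block $B$ is $0$ if $B$ meets $S_i$, and otherwise it is the number of edges between $B$ and the loose vertices of $S_i$.
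\end{definition}

The blocks are disjoint independent sets of $G$, and we identify a block $\{x\}$ with $x$. If $B$ misses $S_i$, then one of its vertices has at most $\beta k$ neighbors in $S_i$, and the at most $2/\beta$ others have at most $2\beta^3k$ each. Hence
\begin{equation}\label{eq:weights}
w_i(B)\le2\beta k,\qquad\sum_Bw_i(B)\le\rho_ik^2.
\end{equation}
Moreover,
\begin{equation}\label{eq:degree}
\deg_{H_\eta}(B)+\sum_{i\in I_\eta}w_i(B)\le\begin{cases}(1+\eps)k&\text{if }|B|=1,\\(1-\beta/2)k&\text{if }|B|\ge2.\end{cases}
\end{equation}
For $|B|=1$ this is the degree bound in $G$. For a pair in $M_i$ the left side is at most $(4\beta^3+\beta^7)k$. For a vertex with partners, each partner removes more than $\beta k$ edges from the count and adds at most $(2\beta^3+\beta^7)k$ to it.

\begin{lemma}\label{lem:sparse}
Let $0<\gamma\le\beta/2$, and let $H'$ arise from $H_\eta$ by adding vertices and edges. Suppose that all new vertices, all ends of new edges and all blocks of size at least two have degree at most $(1-\gamma)k$ in $H'$. Then $H'$ is $(\gamma\eta/4)$-sparse.
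\end{lemma}

\begin{proof}
Suppose that a $k$-set $X$ contains fewer than $\gamma\eta k^2/4$ non-edges. Each vertex of the three listed kinds has at least $\gamma k-1$ non-neighbors in $X$, so $X$ contains at most $3\eta k/4$ of them. The others induce the same graph in $H'$ as in $G$, and they lie outside the kept pieces. Extend them to a $k$-set $Q\subseteq V(G)$. Then $\nn(Q)\le\eta k^2$, so by \eqref{eq:max} we have $|Q\cap Q_j|\ge k/2$ for some $j\in I_\eta$. But $|Q\cap Q_j|\le3\eta k/4+|Q_j\setminus S_j|<k/2$.
\end{proof}

A proper $k$-coloring of $H_\eta$ is \emph{light} if every color class has total $w_i$-weight at most $k/4$, for every $i\in I_\eta$. The swapping argument in the next proof is adapted from Aharoni, Berger and Ziv \cite{ABZ}.

\begin{lemma}[Extension Lemma]\label{lem:extend}
Let $f$ be a light coloring of $H_\eta$, and for $i\in I_\eta$ let $C_i\subseteq[k]$ have size $D_i$. Then $G$ has a proper $k$-coloring in which each color $c$ is used exactly
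\[|I_\eta|+|f^{-1}(c)|-|\{i:c\in C_i\}|\]
times.
\end{lemma}

\begin{proof}
Give all vertices of each block the color of that block. Let $b_i$ blocks meet $S_i$. They have distinct colors; let $e_i$ of these colors lie in $C_i$. From each of these $e_i$ blocks, uncolor one vertex in $S_i$. Call the vertices that are still colored \emph{precolored}.

Let $P_i$ be the set of colors that lie neither in $C_i$ nor on a block meeting $S_i$. Then $|P_i|=k-D_i-b_i+e_i=|S_i|-|M_i|-b_i+e_i$, which is the number of uncolored vertices in $S_i$. It suffices to color these vertices bijectively from $P_i$ while keeping the coloring proper. Indeed, $c$ is then used on $S_i$ once, plus once if $f$ gives $c$ to a pair of $M_i$, minus once if $c\in C_i$. Summing over $i$ and adding the vertices outside the kept pieces gives the stated count.

Take a proper partial extension that is injective into $P_i$ on each piece and colors as many vertices as possible. Suppose that some $v_j\in S_j$ is uncolored, and let $c\in P_j$ be unused on $S_j$. Call a loose vertex \emph{good} if it has no precolored neighbor of color $c$. If $c\in P_i$, then $S_i$ has at least $0.7k$ good vertices, since $f$ is light.

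Choose a good $u_j\in S_j$ that is uncolored or whose color appears on no neighbor of $v_j$ outside $S_j$. Let $I'$ be the set of all $i\ne j$ such that $c\in P_i$ and some $v_i\in S_i$ has color $c$. For $i\in I'$ let $W_i$ consist of the good vertices $u\in S_i$ that are not adjacent to $u_j$ and whose color, if they have one, appears neither on $u_j$ nor on a neighbor of $v_i$ outside $S_i$. By Lemma~\ref{lem:pieces}(ii), $|W_i|\ge k/2$, and the edges between different sets $W_i$ form a graph of maximum degree at most $2\beta^3k$. Theorem~\ref{thm:haxell} gives pairwise non-adjacent vertices $u_i\in W_i$.

For every $i\in I'\cup\{j\}$ simultaneously, give $u_i$ the color $c$ and, if $v_i\ne u_i$, give $v_i$ the old color of $u_i$. If $u_i$ had no color, then $v_i$ is left uncolored. The new class of $c$ is independent. No $v_i$ conflicts with a vertex whose color did not change. The vertices $v_i$ with $i\in I'$ are pairwise non-adjacent, as they all had color $c$, and none of them receives the new color of $v_j$. So the coloring is proper and colors one more vertex, a contradiction.
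\end{proof}

\section{Absorbers}\label{sec:abs}

Here we color sparse graphs that have $O(k)$ vertices. When $k$ divides the order, results of this kind form the non-extremal cases in \cite{CLSW,GHH}. We include a proof because we need all orders and a description of the exception.

\begin{lemma}\label{lem:small}
For all $r_1$ and $\zeta>0$ there is $\eps>0$ such that the following holds for large $k$. Let $H$ be a $\zeta$-sparse graph with $|H|\le r_1k$ and $\Delta(H)\le(1+\eps)k$. Then either $H$ has an equitable $k$-coloring, or $|H|=2k$, $H$ contains $K_{a,2k-a}$ for some odd $a$, and $H$ has a proper coloring with class sizes $3,1,2,\dots,2$.
\end{lemma}

\begin{proof}
Let $F$ be the complement of $H$. We may assume that $|H|>k$ and that $\zeta$ is small. By Fact~\ref{fact:sparse}, any $(1-\zeta/2)k$ vertices span at least $\zeta k^2/2$ edges of $F$.

\medskip\noindent\emph{Case 1: $|H|=2k$.} Suppose that $F$ has no perfect matching. By Tutte's theorem there is a set $T$ such that $F-T$ has at least $|T|+2$ odd components. Then $|T|<(1-\zeta/2)k$. Since $\delta(F)\ge(1-\eps)k-1$, every component of $F-T$ has at least $\zeta k/4$ vertices. So $|T|\le8/\zeta$, and then every component has more than $2k/3$ vertices. Hence $T=\emptyset$ and $F$ consists of two odd components, each nearly complete. Take a triangle in one, a single vertex in the other, and a perfect matching of the rest.

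\medskip\noindent\emph{Case 2: $|H|=rk$ with $r\ge3$.} Let $\phi=\zeta/(100r^3)$ and $\eps\ll\phi$. Any $r-1$ vertices of $F$ have at least $(1-\zeta/2)k$ common neighbors outside any given set of $\zeta k/4$ vertices, and these neighbors span an edge. So we can greedily find a $K_{r-1}$ in the common neighborhood of any two vertices while avoiding such a set. Given $S=\{u_1,\dots,u_r\}$, take a clique $\{v_1,\dots,v_r\}$ and, for each $i$, a $K_{r-1}$ in the common neighborhood of $u_i$ and $v_i$, all disjoint. Their union is an $(S,r)$-absorber, and there is room for $\phi|F|$ disjoint ones. Lemma~\ref{lem:NP} gives a $\xi$-absorbing set $A$ with $|A|\le\phi|F|$.

\begin{claim}\label{claim:frac}
If $F'$ arises from $F-A$ by deleting at most $\eps k$ edges at each vertex, then $F'$ has a fractional $K_r$-factor.
\end{claim}

\begin{proof}
If not, Farkas' Lemma gives vertex weights $y$ with negative sum such that every $K_r$ has nonnegative weight. Put $\kappa=|F'|/r\ge(1-\phi)k$. Order the vertices by increasing $y$, and say that the $x$-th vertex has \emph{height} $x/\kappa$. Every vertex has at most $(1+2\phi)\kappa-1$ non-neighbors, itself included, and any $(1-\zeta/4)\kappa$ vertices span an edge.

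Let $K^0$ be the $K_r$ obtained by always choosing the lowest common neighbor. It starts with the lowest vertex, and for $m\ge2$ its $m$-th vertex has height at most $m-1+\lambda$, where $\lambda=2r\phi$. For $1\le j<r$ build $K^j$ in the same way, except that its $j$-th and $(j+1)$-th vertices form an edge among the lowest $\lceil(1-\zeta/4)\kappa\rceil$ common neighbors. These two have height at most $j-\zeta/8$, and the other vertices obey the same bounds as in $K^0$. Let $K$ be $K^j$ with probability $p=\zeta/(8r)\ge\lambda$ for each $j\ge1$, and $K^0$ otherwise.

Let $z\in(i-1,i]$ be the height of a vertex, and let $Z$ count the vertices of $K$ of height at most $z$. Always $Z\ge i-1$. We check that $\EE Z\ge z$.
\begin{itemize}
\item If $z\ge i-\zeta/8$, then always $Z\ge i$.
\item If $i\ge2$ and $z<i-1+\lambda$, then $Z\ge i$ for $K=K^{i-1}$, so $\EE Z\ge i-1+p\ge z$.
\item Otherwise $Z\ge i$ unless $K=K^i$, so $\EE Z\ge i-p\ge z$.
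\end{itemize}
Summation by parts now gives $\EE\,y(K)\le\kappa^{-1}\sum_vy(v)<0$, a contradiction.
\end{proof}

Apply the claim $m$ times, for a large constant $m$. Before each application delete the edges whose accumulated weight has reached $1$; there are at most $rm$ of them at each vertex. In the average of the $m$ fractional factors every pair has weight at most $2/m$. By Theorem~\ref{thm:kahn}, some $K_r$-tiling of $F-A$ misses at most $\xi|F|$ vertices, and $A$ absorbs them.

\medskip\noindent\emph{Case 3: $|H|=rk+q$ with $0<q<k$.} Choose $\eps\ll\nu\ll\zeta,1/r_1$. If $q>\nu k$, add a disjoint $K_{k-q}$ to $H$. The new graph is $(\zeta\nu/2)$-sparse and its complement is connected. So Case 1 or 2 gives an equitable coloring, which restricts to one of $H$.

If $q\le\nu k$, greedily remove $q$ disjoint copies of $K_{r+1}$ from $F$, choosing the last two vertices of each as an edge in a common neighborhood. With $k'=k-q$ in place of $k$, the remainder of $H$ has $rk'$ vertices, is $(\zeta/2)$-sparse, and has maximum degree at most $(1+3\nu)k'$. We are done by the earlier cases, unless $r=2$ and the remainder of $F$ consists of two nearly complete odd components. In that event, break up one removed triangle and match its three vertices to vertices of these components. Exactly one component is now left with an odd number of vertices. Take a triangle in it and a perfect matching of the rest.
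\end{proof}

\section{Almost Equitable Colorings}\label{sec:large}

We now turn to sparse graphs with many vertices. Here the coloring itself has to be made light.

\begin{lemma}\label{lem:large}
For every sufficiently small $\beta$ with $1/\beta\in\mathbb N$ there are $\eps>0$ and $r_0\in\mathbb N$ such that the following holds for large $k$. Let $H$ be a $\beta^{14}$-sparse graph with $|H|\ge r_0k$ and $\Delta(H)\le(1+\eps)k$. Let $w_i$, $i\in I$, be nonnegative integer weights on $V(H)$ such that, for all $i$ and $v$,
\[w_i(v)\le2\beta k,\qquad\sum_{v'}w_i(v')\le\beta k^2,\qquad\sum_{i'}w_{i'}(v)\le2k.\]
Then $H$ has an equitable $k$-coloring in which every class has $w_i$-weight at most $k/4$ for every $i$.
\end{lemma}

The proof occupies the rest of this section. Put $N=|H|$, $r=N/k$ and
\[\zeta=\beta^{14},\quad\sigma=\zeta/10^4,\quad\theta=\sigma^5,\quad\xi=\theta^4,\quad M=10\xi^{-3},\quad\Lambda=\beta^{-1/3}.\]
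Note that $\Lambda$ is much larger than $\ln(1/\xi)$. We take $\eps=1/(2M)$ and choose $r_0$ large. Constants hidden in $O(\cdot)$ and $\Omega(\cdot)$ depend only on $\beta$.

\subsection{Capacities}

For each $i\in I$ and each power of two $u$, consider the set $X=\{v:uk<w_i(v)\le2uk\}$. If it is nonempty, we call it a \emph{level set} and put
\[u_X=u,\qquad\kappa_X=\big\lceil\Lambda(|X|/k+u^{-1/2})\big\rceil.\]
Level sets are counted once for each pair $(i,u)$. We have $1/(2k)\le u_X<2\beta$ and $|X|\le k^2$, and
\begin{equation}\label{eq:col}
\sum_{X\ni v}u_X\le2\qquad\text{for every vertex }v.
\end{equation}
It suffices to find an equitable coloring that uses each color at most $2\kappa_X$ times on each level set $X$. Indeed, summing over the level sets of $w_i$, a class then has weight at most
\[\sum_X4u_Xk\kappa_X\le8\Lambda\sum_X\big(u_X|X|+k\sqrt{u_X}\big)\le8\Lambda(\beta+5\sqrt\beta)k\le k/4.\]
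A \emph{test set} is a level set or the neighborhood of a vertex.

\subsection{A random greedy coloring}

We first partition $V(H)$ into \emph{layers} $V_1,\dots,V_M$. Let $W$ be the union of the first $(1-\theta)M$ layers, and call a vertex \emph{early} if it lies in one of the first $M/10$ layers. We require the following.
\begin{enumerate}[(L1)]
\item Each layer contains at most $(1+2\eps)k/M$ neighbors of any vertex, and at most $2(|X|+k)/M$ vertices of any test set $X$.
\item If $\deg(v)\ge(1-\zeta/2)k$, then the early neighbors of $v$ span at least $\zeta k^2/500$ non-edges.
\item $(1-5\theta/4)N\le|W|\le(1-3\theta/4)N$.
\end{enumerate}
Assign the layers independently and uniformly. Each condition in (L1) and (L2) fails with probability $e^{-\Omega(k)}$, by Fact~\ref{fact:sparse} and the inequalities of Chernoff and McDiarmid. By Lemma~\ref{lem:LLL}(i) they all hold with probability at least $e^{-N/k}$, whereas (L3) fails with probability $e^{-\Omega(N)}$. So a suitable partition exists, and we fix one.

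We use $K=k+h$ colors, where $h=\lfloor\xi k\rfloor$. Process $W$ layer by layer, in a fixed order within each layer. Each vertex $v$ picks $\psi(v)$ uniformly from the list of colors not picked by its neighbors in earlier layers. By (L1), the list of a vertex $v\in V_j$ has size at least
\[\ell(v)=(1-j/M)k\ge\theta k.\]
So, whatever happened before, $v$ picks a given color with probability at most $1/\ell(v)$. The distribution of $\psi$ is invariant under permutations of the colors. If we generate the choices from independent random variables, one per vertex, then $\psi(v)$ depends only on the variables within distance $M$ of $v$.

\begin{claim}\label{claim:conc}
Let $g\colon[K]^W\to\mathbb R$ change by at most $a_v$ when the color of $v$ is changed. Then
\[\PP\big(|g(\psi)-\EE g(\psi)|\ge s\big)\le2\exp\Big(-\Omega\Big(\frac{s^2}{\max_va_v\cdot\sum_va_v}\Big)\Big).\]
\end{claim}

\begin{proof}
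Consider two runs that agree before $v$ and differ at $v$, and couple every later choice optimally. If the runs differ at $m$ neighbors of $x$ in earlier layers, then they differ at $x$ with probability at most $m/(\theta k)$. Let $A$ be the adjacency matrix of $H$ and $B=\sum_{j<M}(A/(\theta k))^j$. By induction over the layers, the runs differ at $x$ with probability at most $B_{vx}$. Hence the increment at $v$ of the Doob martingale of $g$ is at most $b_v=\sum_xB_{vx}a_x$ in absolute value. The matrix $B$ is symmetric and has row sums $O(1)$, so $\sum b_v^2=O(\max a_v\cdot\sum a_v)$. Azuma's inequality completes the proof.
\end{proof}

Let $F_0(v)$ be the set of colors picked by no neighbor of $v$.

\begin{claim}\label{claim:slack}
For each $v\in V(H)$ we have $\EE|F_0(v)|\ge h+9\sigma k$. Moreover, $|F_0(v)|\ge h+4\sigma k$ with probability $1-e^{-\Omega(k)}$.
\end{claim}

\begin{proof}
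This is trivial if $\deg(v)<(1-\zeta/2)k$. Otherwise let $x',x$ be non-adjacent early neighbors of $v$, with $x'$ processed first. At most $0.21k$ vertices of $N(v)\cup N(x)$ precede $x$, and all early vertices have lists of size at least $0.9k$. So with probability at least $3/4$, none of these vertices other than $x'$ picks the color $\psi(x')$. In that case $x$ picks this color with probability at least $1/K$. For a fixed $x$, these events are disjoint for different $x'$. By (L2), the expected number of neighbors of $v$ that repeat a color already seen in $N(v)$ is therefore at least $(\zeta k^2/500)/(2k)=10\sigma k$. This gives the first statement, and Claim~\ref{claim:conc} gives the second.
\end{proof}

A color is \emph{full} on a level set $X$ once $\kappa_X$ vertices of $X$ have picked it.

\begin{claim}\label{claim:full}
With probability $1-e^{-\Omega(\sqrt k)}$, at most $\xi^3u_Xk$ colors ever become full on a given level set $X$.
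\end{claim}

\begin{proof}
Write $u=u_X$ and $\kappa=\kappa_X$. By (L1),
\[\mu:=\sum_{v\in X\cap W}\frac1{\ell(v)}\le2\Big(\frac{|X|}k+1\Big)\sum_{j\le(1-\theta)M}\frac1{M-j}\le2\Big(\frac{|X|}k+1\Big)\Big(1+\ln\frac1\theta\Big)\le\frac\kappa{e^2}.\]
Let $m=\lfloor\xi^3uk\rfloor+1$. The probability that $m$ colors become full is at most
\[\binom Km\Big(\frac{\mu^\kappa}{\kappa!}\Big)^m\le\big(6\xi^{-3}u^{-1}e^{-\kappa}\big)^m\le e^{-\kappa m/2},\]
since $\kappa\ge\Lambda u^{-1/2}$. Finally, $\kappa m\ge u^{-1/2}(\xi^3uk)^{1/2}=\Omega(\sqrt k)$.
\end{proof}

When $v$ is processed, a color is \emph{dangerous} for $v$ if a neighbor of $v$ in the same layer has already picked it, or if it is already full on a level set containing $v$. Call $v$ \emph{unlucky} if it has at most $3\xi^3k$ dangerous colors and picks one of them. Given the past, this has probability at most $3\xi^3/\theta\le\xi^2$. For $A,B\subseteq[K]$ put
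\[Y(A,B)=\sum_{v\in W:\ \psi(v)\in A}|F_0(v)\cap B|.\]

\begin{claim}\label{claim:outcome}
Some outcome has all the following properties.
\begin{enumerate}[(R1)]
\item The conclusions of Claims~\ref{claim:slack} and~\ref{claim:full} hold for all vertices and level sets.
\item Each test set $X$ contains at most $\theta(|X|+k)$ unlucky vertices. For every set of $h$ colors, it also contains at most $\theta(|X|+k)$ vertices with these colors.
\item At most $2\xi^2N$ vertices are unlucky.
\item For all $A\subseteq[K]$, $|\psi^{-1}(A)|$ differs from $|A||W|/K$ by at most $\xi^2N$.
\item For all $A,B\subseteq[K]$, $Y(A,B)\ge2\sigma r|A||B|-\xi^2Nk$.
\end{enumerate}
\end{claim}

\begin{proof}
Each count in (R2) is stochastically dominated by a binomial variable with parameters $|X|$ and $\theta^3$. It therefore exceeds the bound with probability at most $(e\theta^2)^{\theta k}$. This beats the at most $(3/\xi)^{\xi k}$ choices of $h$ colors. So (R1) and (R2) amount to avoiding $O(kN)$ events of probability $e^{-\Omega(\sqrt k)}$, each sharing variables with $k^{O(1)}$ others. By Lemma~\ref{lem:LLL}(i) they hold with probability at least $e^{-N/k}$.

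Property (R3) fails with probability $e^{-\Omega(N)}$. By symmetry and Claim~\ref{claim:conc}, so does (R4) for a fixed $A$. For (R5), symmetry shows that $\EE Y(\{a\},\{b\})$ has the same value $y$ for all $a\ne b$. Then $K(K-1)y\ge\sum_{v\in W}(\EE|F_0(v)|-1)$, so $y\ge2\sigma r$ by Claim~\ref{claim:slack}. Thus $\EE Y(A,B)\ge2\sigma r(|A||B|-K)$. Changing one color changes $Y(A,B)$ by at most $4k$. By Claim~\ref{claim:conc}, (R5) fails for fixed $A,B$ with probability $e^{-\Omega(N)}$.

In total, (R3)--(R5) fail with probability at most $4^{K+1}e^{-\Omega(N)}$. This is less than $e^{-N/k}$ because $N\ge r_0k$ and $r_0$ is large.
\end{proof}

Fix such an outcome. By (R1) and \eqref{eq:col}, no vertex has more than $3\xi^3k$ dangerous colors. So the vertices of $W$ that are not unlucky are properly colored, with each color used at most $\kappa_X$ times on each level set $X$.

Call a color $c$ \emph{bad} if one of the following holds:
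\begin{itemize}
\item more than $\theta r$ unlucky vertices picked $c$;
\item $|\psi^{-1}(c)|>|W|/K+\theta r/4$;
\item $|\psi^{-1}(c)|<|W|/K-\theta r/4$;
\item $c\in F_0(v)$ for fewer than $\frac32\sigma N$ vertices $v\in W$.
\end{itemize}
By (R3), (R4), and (R5) with $A=[K]$, each of the four conditions holds for at most $4\xi^2k/\theta\le h/4$ colors. Discard exactly $h$ colors, including all bad ones, and rename the others $1,\dots,k$. Uncolor the unlucky vertices and the vertices with a discarded color. We keep the name $\psi$ for the resulting proper partial $k$-coloring. Let $F(v)\subseteq[k]$ be the set of colors on no neighbor of $v$; these colors are \emph{free} at $v$. From (L1), (L3) and Claim~\ref{claim:outcome} we read off:
\begin{enumerate}[(P1)]
\item Each test set $X$ contains at most $4\theta(|X|+k)$ uncolored vertices.
\item Each class has size between $(1-3\theta)r$ and $\lfloor r\rfloor$. In particular, at most $3\theta N$ vertices are uncolored.
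\item Each vertex has at least $4\sigma k$ free colors.
\item Each color is free at no fewer than $\sigma N$ colored vertices.
\item For all $A,B\subseteq[k]$, $\sum_{v:\,\psi(v)\in A}|F(v)\cap B|\ge2\sigma r|A||B|-4\theta Nk$.
\end{enumerate}

\subsection{Exact balancing}

By (P2) we can give each uncolored vertex $x$ a \emph{target} color $j(x)$ so that adding one to class $j(x)$, for every $x$, makes the class sizes differ by at most one. Each color is the target of at most $4\theta r$ vertices.

An \emph{option} for $x$ is a pair $(y,z)$ of colored vertices such that $\psi(y)$, $\psi(z)$ and $j(x)$ are distinct and
\[\psi(y)\in F(x),\qquad\psi(z)\in F(y),\qquad j(x)\in F(z).\]
The option \emph{assigns} $\psi(y)$ to $x$, $\psi(z)$ to $y$, and $j(x)$ to $z$. This enlarges class $j(x)$ by one and leaves the other sizes unchanged.

We count the options for $x$. Let $A=F(x)\setminus\{j(x)\}$. Let $B$ be the set of colors other than $j(x)$ whose class has at least $\sigma r/2$ vertices at which $j(x)$ is free. Then $|A|\ge3\sigma k$ by (P3), and $|B|\ge\sigma k/3$ by (P2) and (P4). By (P5) there are at least
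\[2\sigma^3Nk-4\theta Nk-N\ge\sigma^3Nk\]
pairs $(y,b)$ with $\psi(y)\in A$, $b\in F(y)\cap B$ and $b\ne\psi(y)$. Each of them gives at least $\sigma r/2$ choices of $z$. So $x$ has at least $\sigma^4N^2/2$ options.

Let every uncolored vertex choose one of its options, independently and uniformly. Let $p(v,c)$ be the expected number of chosen options that assign $c$ to $v$. If $v$ is uncolored, at most $rN$ of its options do so, and hence $p(v,c)\le2/(\sigma^4k)$. Now let $v$ be colored. Each $x$ has at most $r$ options with $y=v$ and $\psi(z)=c$. Each $x$ with target $c$ has at most $N$ options with $z=v$. Therefore
\[p(v,c)\le\frac{3\theta N\cdot r+4\theta r\cdot N}{\sigma^4N^2/2}=\frac{14\sigma}k.\]
Together with (P1) this gives, for every test set $X$ and every color $c$,
\begin{equation}\label{eq:p}
p(X,c):=\sum_{v\in X}p(v,c)\le22\sigma(|X|/k+1).
\end{equation}

We apply Lemma~\ref{lem:LLL}(ii), with one variable for each uncolored vertex, to two kinds of bad events.

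The first kind says that the options of two given vertices share a vertex or assign the same color to adjacent vertices. Given the option of $x$, the expected number of such clashes with other options is at most $2\cdot14\sigma+3\cdot66\sigma$. So these events contribute at most $904\sigma<1/4$ to the sum at $x$.

The second kind says, for a level set $X$ and a color $c$, that the options of $\kappa=\kappa_X$ given vertices all assign $c$ to a vertex of $X$. By \eqref{eq:p} we have $p(X,c)\le22\sigma\kappa$, and so
\[2^\kappa\frac{p(X,c)^{\kappa-1}}{(\kappa-1)!}\le2^\kappa(120\sigma)^{\kappa-1}\le4^{-\kappa}\le\frac{u_X}{100}.\]
The option of $x$ makes three assignments. By \eqref{eq:col}, these events contribute at most $3\cdot2/100<1/4$ to the sum at $x$.

Hence there is a choice of options with no bad event. Carry out all their assignments. Every assigned color is free at its vertex, so the resulting coloring is proper. It is equitable by the choice of the targets, and it uses each color at most $2\kappa_X$ times on each level set $X$. This proves Lemma~\ref{lem:large}.\qed

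\section{Finishing the proof}\label{sec:finish}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have already seen that $k$-exceptional graphs have no equitable $k$-coloring. For the converse, fix $\beta$ small enough for Section~\ref{sec:near} and Lemma~\ref{lem:large}, and take $r_0\ge1/\beta$ from that lemma. Put
\[c_0=\beta^3/10^5,\qquad\eta_1=\min\{\beta^{12},c_0/r_0\},\qquad\eta_0=\eta_1e^{-3r_0/c_0}.\]
Choose $\eps\le\eta_0$ small enough for the applications of Lemmas~\ref{lem:small} and~\ref{lem:large} below, and then choose $k_0$ large.

Let $G$ satisfy the hypotheses and not be $k$-exceptional. We may assume that $|G|>k$. By Lemma~\ref{lem:extend} it suffices to find some $\eta$ and a light coloring of $H_\eta$ whose class sizes satisfy one of the conditions of Lemma~\ref{lem:balance}, for the numbers $D_i$ with $i\in I_\eta$.

Write $H$ for $H_{\beta^{12}}$, in which all pieces are kept, and put $D=\sum_iD_i$. By \eqref{eq:degree} and Lemma~\ref{lem:sparse} with $\gamma=\beta/2$, the graph $H$ is $\beta^{14}$-sparse, and it remains so if we add isolated vertices. By \eqref{eq:weights} and \eqref{eq:degree}, its degrees and weights are as required in Lemma~\ref{lem:large}.

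\medskip\noindent\emph{Case 1: $|H|\ge r_0k$.} Lemma~\ref{lem:large} gives a light equitable coloring, so condition (a) holds.

\medskip\noindent\emph{Case 2: $|H|<r_0k\le D$.} Add isolated vertices of weight zero until there are $r_0k$ vertices, and apply Lemma~\ref{lem:large}. We obtain a light coloring of $H$ with classes of size at most $r_0\le D/k$, so condition (b) holds.

\medskip\noindent\emph{Case 3: $|H|<r_0k$ and $D<r_0k$.} Let $g(x)$ be the number of indices $i$ with $\nn(Q_i)>xk^2$. By Lemma~\ref{lem:flex},
\[\int_0^\infty g(x)\,dx=\sum_i\frac{\nn(Q_i)}{k^2}\le\frac{|H|+D}k\le2r_0.\]
As $c_0\ln(\eta_1/\eta_0)=3r_0$, there is $\eta\in[\eta_0,\eta_1]$ with $\eta g(\eta)\le c_0$. Put $r=r_0+2g(\eta)$. Then $|H_\eta|\le rk$ and $\eta r\le3c_0$. In particular $r\le3c_0/\eta_0$ is bounded independently of $\eps$ and $k$. Every kept piece has $\rho_i\le10\eta\beta^{-3}$.

Let $m=\lceil200\eta\beta^{-3}k\rceil$, so that $m\le k/(40r)$. For each $i\in I_\eta$, list the blocks with $w_i(B)\ge k/(20r)$ by decreasing weight. Cut the list into consecutive groups of size $m$, the last one possibly smaller, and make each group a clique. Call the resulting graph $H'$.

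The number of edges added at $B$ on behalf of $i$ is at most $w_i(B)/2$. So \eqref{eq:degree} shows that $\Delta(H')\le(1+\eps)k$. It also shows that the ends of new edges and the blocks of size at least two have degree at most $(1-\gamma)k$, where $\gamma=1/(50r)$. By Lemma~\ref{lem:sparse}, $H'$ is $(\gamma\eta/4)$-sparse, and $\gamma\eta$ is bounded below independently of $\eps$ and $k$. Hence Lemma~\ref{lem:small} applies to $H'$.

The coloring that it gives has classes of size at most $r$, and we claim that it is light. The unlisted blocks of a class have total $w_i$-weight at most $k/20$. A class has at most one block in each group, and a block outside the first group weighs at most the average of the preceding group. By \eqref{eq:weights}, the listed blocks of a class thus have total weight at most $2\beta k+\rho_ik^2/m\le2\beta k+k/20$. The claim follows.

If this coloring is equitable, condition (a) holds. Otherwise $|H'|=2k$, $H'$ contains $K_{a,2k-a}$ with $a$ odd, and the class sizes are $3,1,2,\dots,2$. Condition (c) then holds unless $D_i=0$ for all $i\in I_\eta$, so suppose that this is the case. Every vertex of $H'$ has degree at least $2k-\Delta(H')>(1-\gamma)k$. So all blocks are single vertices and no edge was added. Thus $H'$ is the graph obtained from $G$ by deleting the kept pieces, and $M_i=\emptyset$ for $i\in I_\eta$. Each kept piece is then a clique of size $k$. This makes $G$ $k$-exceptional, contrary to our assumption.
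\end{proof}

Corollary~\ref{cor:local} follows at once. The $2k$-vertex part of a $k$-exceptional graph has no equitable $k$-coloring, so a graph as in the corollary is not $k$-exceptional.

\begin{proof}[Proof of Theorem~\ref{thm:reed}]
We verify the hypothesis of Theorem~\ref{thm:main}. Let $F$ be the complement of the subgraph induced by $k+s$ vertices, where $1\le s\le k/100$. Then $\delta(F)\ge s-t-1$ and $\alpha(F)\le k-t$. Suppose that a maximum matching of $F$ has at most $s-1$ edges. Its set $U$ of unmatched vertices is independent and has size at least $k-s+2$.

Let $Z$ be the set of matched vertices with at least two neighbors in $U$. Counting the edges at $U$ gives
\[(s-t-1)|U|\le|Z||U|+2(s-1)<(|Z|+1)|U|,\]
so $|Z|\ge s-t-1$. Let $Z'$ be the set of vertices matched to $Z$. An edge between $Z'$ and $U$ would create an augmenting path of length three. An edge inside $Z'$ would then create one of length five. So $U\cup Z'$ is an independent set of size at least $k-t+1$, a contradiction.
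\end{proof}

\section{Final Remarks}

The constant $\eps$ produced by our proof is very small, and we made no attempt to compute it. Corollary~\ref{cor:local} is false for $\eps=1/5$. To see this, let $5$ divide $2k+1$ and replace each vertex of $C_5$ by a clique of size $(2k+1)/5$. This graph has maximum degree less than $6k/5$ and independence number two, so it is not $k$-colorable. Its complement has a Hamilton cycle, so every subgraph on at most $2k$ vertices is equitably $k$-colorable.

\begin{question}
Does Corollary~\ref{cor:local} hold for every $\eps<1/5$ when $k$ is large?
\end{question}

Theorem~\ref{thm:KS} and Corollary~\ref{cor:factor} treat the two ends of the range $0<\alpha(G)<n/r$. Our argument does not reach the values in between. It relies on near-cliques being the only tight structure, and this fails once blow-ups of $C_5$ satisfy the degree bound. The two results suggest the following common extension.

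\begin{question}
Let $r\ge4$ and let $n/r$ be a large integer. Does every $n$-vertex graph with $\alpha(G)<n/r$ and $\delta(G)\ge(1-\frac2r)n+\alpha(G)$ have a $K_r$-factor?
\end{question}

A positive answer that is uniform in $r$ would imply Reed's conjecture for all large $\Delta$, since one may pad the complement with isolated vertices.

\end{document}
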